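\documentclass[12pt,oneside,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\h}{\mathfrak h}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\midd}{\mathrm{mid}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\supp}{supp}
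\DeclareMathOperator{\ran}{ran}

\title[Stability conditions in complex Calabi--Yau dimension]{Stability conditions and ADE quivers in complex Calabi--Yau dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be an ADE quiver with Coxeter number $h$. For every complex Calabi--Yau dimension $s$ with $\Re s>2-2/h$ we identify the principal component of the associated stability space with the universal cover of $\h^{\reg}/W$, so that central charges become twisted periods. The bound is sharp: when $\Re s<2-2/h$ there are no stability conditions.
\end{abstract}
\maketitle

\section{Introduction}

Bridgeland, Qiu and Sutherland \cite[Theorem 1.1(a)]{BQS} showed that the stability space of the CY$_N$ category of the $A_2$ quiver, taken modulo spherical twists, is the same for all integers $N\geq 2$, and that its central charges are twisted periods. This paper determines how far their theorem extends when $A_2$ is replaced by any ADE quiver, and $N$ by a complex number $s$. The answer, Theorem \ref{main}, has three notable aspects. The proof is uniform in the Dynkin type and uses no quadratic differentials. The description remains valid \emph{below} Calabi--Yau dimension two. Finally, it stops at a sharp threshold, beyond which stability conditions do not exist.

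\subsection{Statement of results}
Fix an ADE quiver $Q$ with $n\geq 2$ vertices and Coxeter number $h$. Let $\D$ be its Calabi--Yau-$\X$ category over $\C$, in the sense of Ikeda and Qiu \cite{IQ1}. This does not depend on the orientation, so we take each vertex to be a source or a sink. The Serre functor of $\D$ is written $[\X]$. By a \emph{shift} we mean any functor $[d]$ with $d\in\Z\oplus\Z\X$, and we put $\Hom^*(E,F)=\bigoplus_d\Hom(E,F[d])$. The category is generated by the shifts of objects $S_1,\dots,S_n$ with
\[\Hom^*(S_i,S_i)=\C\oplus\C[-\X],\quad \Hom^*(S_i,S_j)=\C[-1],\quad \Hom^*(S_j,S_i)=\C[1-\X]\]
for each arrow $i\to j$, and no other morphisms. The group $K=K_0(\D)$ is free on these objects over $\Z[q^{\pm1}]$, where $q$ acts by $[\X]$. The spherical twists $\Tw_i$ in the $S_i$ satisfy the braid relations \cite{ST}, so the Artin group $\Br$ of $Q$ acts on $\D$.

For $s\in\C$, let $V_s\cong\C^n$ be the space of homomorphisms $U\colon K\to\C$ with $U(E[\X])=e^{i\pi s}U(E)$. We denote by $\Stab_s(\D)$ the set of locally finite stability conditions $(Z,\cP)$ on $\D$ such that
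\begin{equation}\label{gepner}
Z\in V_s,\qquad \cP(\phi)[\X]=\cP(\phi+\Re s),
\end{equation}
and which have the following support property: for each $U\in V_s$ the ratio $U(E)/Z(E)$ is bounded on semistable objects. It is a complex manifold, locally isomorphic to $V_s$. When $\Re s\geq 2-2/h$ it contains a point $\sigma_G$ induced by the Gepner stability condition on the derived category of $Q$. Let $\Stab^\circ_s(\D)$ be the connected component of this point.

Let $\h$ be the Cartan subalgebra, $R$ the root system, $W$ the Weyl group, and $\h^{\reg}\subset\h$ the complement of the root hyperplanes. Let $Y$ be the universal cover of $\h^{\reg}$, so that $Y/\Br=\h^{\reg}/W$. A \emph{twisted period} with parameter $\nu$ is a function $f$ on $Y$, homogeneous of degree $1+h\nu$, such that
\begin{equation}\label{dunkl}
\partial_\xi\partial_{\xi'} f=\nu\sum_{\alpha>0}\frac{\alpha(\xi)\,\alpha(\xi')}{\alpha(x)}\,\partial_{\alpha^\vee}f\qquad(\xi,\xi'\in\h).
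\end{equation}
These are the twisted periods of the Frobenius manifold $\h/W$; see \cite{Du}.

\begin{thm}\label{main}
\begin{itemize}
\item[(a)] Suppose $\Re s>2-2/h$. There is a $\Br$-equivariant isomorphism of complex manifolds $Y\cong\Stab_s^\circ(\D)$. Thus $\Br$ acts freely, and
\[\Stab^\circ_s(\D)/\Br\;\cong\;\h^{\reg}/W.\]
The central charges $Z(S_1),\dots,Z(S_n)$ form a basis of the twisted periods with parameter $\nu=(s-2)/2$.
\smallskip
\item[(b)] The space $\Stab_s(\D)$ is non-empty if and only if $\Re s\geq 2-2/h$. When $\Re s<2-2/h$ there is not even a slicing satisfying \eqref{gepner}.
\end{itemize}
\end{thm}

For $A_2$ the twisted periods are the integrals $\int(x^3+ax+b)^{(s-2)/2}dx$ of \cite{BQS}, and the range in (a) is $\Re s>4/3$. For $E_8$ the range is $\Re s>29/15$.

Part (a) is false at $s=2-2/h$, where the twisted periods have degree zero and so are not local co-ordinates. On the line $\Re s=2-2/h$ we prove only non-emptiness. We do not address whether $\Stab_s(\D)$ has other components, nor the case $N=\infty$ of \cite{BQS}.

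The idea of the proof is to continue analytically from $s=2$. Changing $s$ moves a slicing an infinite distance, so we use instead finite deformations, in which the Calabi--Yau dimension varies slowly with the $\X$-degree. The radius up to which these exist is controlled by a plurisubharmonic function, and a bound near the Gepner point then gives a bound everywhere. To pass to the limit we need a finiteness statement, Prop. \ref{finite}. Below dimension two this comes from the $q$-deformed Cartan matrix, which stays definite precisely down to $2-2/h$.

\subsection{Related work}
For integer $s=N$, the analogue of (a) for the CY$_N$ category was proved by Thomas \cite{Th} and Bridgeland \cite{B2} when $N=2$, with freeness in all types due to Brav and Thomas \cite{BT}. Types $A$ and $D$ with $N=3$ were treated in \cite{BS}, and type $A$ with any $N$ by Ikeda \cite{Ik}. Qiu and Woolf \cite{QW} proved contractibility for all Dynkin quivers and integers $N\geq2$.

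The closest work is that of Ikeda and Qiu. They introduced equation \eqref{gepner} in \cite{IQ1}, and related its solutions for integer $s$ to stability conditions on the CY$_s$ category. In \cite[Section 10]{IQ2} they conjectured the description by twisted periods, and confirmed it in type $A$ using multi-valued quadratic differentials, whose general theory they develop for large $\Re s$. They formulate the support property differently. We shall see that for $\Re s\geq2$ each point of $\Stab^\circ_s(\D)$ has only finitely many stable objects up to shift. For $\Re s<2$ we make no such claim, and the theorem refers to the definition above.

The existence of $\sigma_G$, and hence the easy half of (b), is due to \cite{IQ1,Q}. We know of no earlier description of a component with $\Re s<2$, even for $A_2$. The value $\nu=-1/h$ is the end of the elliptic range for the connection \eqref{dunkl} in the work of Couwenberg, Heckman and Looijenga \cite{CHL}. The other half of (b) is similar in spirit to Neeman's obstruction to bounded t-structures on perfect complexes \cite{Ne}.

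\section{Layers and slicings}

This section contains the categorical part of the argument. Throughout we put $r=\Re s$, and $\deg(a+b\X)=a+br$.

\subsection{}
We use the Koszul dual model of $\D$. Let $\Lambda=\C Q\oplus(\C Q)^\vee$ be the trivial extension algebra, graded with the second summand in degree one. Let $\T$ be the bounded derived category of finite-dimensional graded $\Lambda$-modules. Then $\D\subset\T$ is the subcategory of perfect complexes, and $[\X]$ is the grading shift. If $P_i$ are the indecomposable projectives, then $S_i=P_i$ at a source and $S_i=P_i[-1]$ at a sink. For $E\in\D$ and $L\in\T$ the space $\Hom^*(E,L)$ has finite dimension, written $\hom^*(E,L)$, and
\begin{equation}\label{serre}
\Hom(E,L)\cong\Hom(L,E[\X])^\vee.
\end{equation}

The thick subcategory $\D_k$ generated by $\Lambda[k\X]$ is equivalent to $D^b(\C Q)$. We call it the $k$th \emph{layer}. Note that $\Hom(\D_k,\D_l)=0$ unless $l\in\{k,k+1\}$. The layers form a semi-orthogonal decomposition, so each $E\in\D$ has components $E_k\in\D_k$, and we put $\supp E=\{k:E_k\neq0\}$. Representing $E$ by a minimal complex shows that $k\in\supp E$ precisely if $\Hom(E,L[a+k\X])\neq0$ for some $a\in\Z$ and some simple quotient $L$ of $\Lambda$. If $k\notin\supp E$, then $E$ is the direct sum of its parts on the two sides of $k$.

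By Happel's theorem \cite{Ha}, the quotient $\T/\D$, which is the stable module category, is equivalent to $D^b(\C Q)$. It therefore has finitely many indecomposables up to shift, and the $h$th power of its Serre functor $[\X-1]$ acts on objects as $[h-2]$. Put
\[\delta=h(\X-2)+2,\qquad\text{so that}\quad\deg\delta>0\iff r>2-2/h.\]
For a module $M$ without projective summands we get $\Omega^{2h-2}M\cong M[-h\X]$. Truncating the minimal projective resolution gives triangles
\begin{equation}\label{period}
M^{(m)}\lra M\lra M[-m\delta]\qquad(m\geq1),
\end{equation}
in which $M^{(m)}\in\D$ is an extension of the objects $M^{(1)}[-j\delta]$ for $0\leq j<m$.

\subsection{}\label{deform}
For a stability condition $\sigma=(Z,\cP)$, write $m_\sigma(E)$ for the mass of $E$ and $\phi^\pm_\sigma(E)$ for its extreme Harder--Narasimhan (HN) phases. For $U\colon K\to\C$ put
\[\|U\|_\sigma=\sup_{E\text{ semistable}}\frac{|U(E)|}{|Z(E)|}=\sup_{E\neq0}\frac{|U(E)|}{m_\sigma(E)}.\]
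We recall the deformation theorem \cite[Lemma 6.4 and Section 7]{B1}. Suppose that $\cP(I)$ has finite length for all intervals $I$ of length at most $\eta$. Then the ball $\|Z'-Z\|_\sigma<\epsilon$ lifts uniquely to a continuous family of locally finite stability conditions through $\sigma$, where $\epsilon>0$ depends only on $\eta$. By uniqueness, deformations within $V_s$ preserve \eqref{gepner}.

Define the length of a path of stability conditions to be $\int\|\dot Z_t\|_{\sigma_t}dt$. Along a path of length $\ell$, the quantities $\pi\phi^\pm(E)$ and $\log m(E)$ change by at most $\ell$. If one $\eta$ works for a whole connected component, then its length metric is complete, and so its closed balls are compact.

\subsection{}\label{gluing}
The following is the inducing construction of \cite{IQ1}, with the layers allowed to vary independently.

\begin{lemma}\label{glue}
Suppose each layer carries a stability condition in which all indecomposables are stable. Suppose that $\phi(F)-\phi(E)\geq1$ whenever $E\in\D_k$ and $F\in\D_{k+1}$ are indecomposable and $\Hom(E,F)\neq0$. Then there is a locally finite stability condition on $\D$ whose stable objects are these indecomposables, with the given masses and phases. The stable factors of $E\in\D$ are the indecomposable summands of the $E_k$.
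\end{lemma}

\begin{proof}
There are no morphisms from higher to lower phase. Filter $E$ by the $E_k$, and filter each $E_k$ by its summands in order of decreasing phase. Two adjacent factors from different layers which are in the wrong order have no extensions, by hypothesis, and can be exchanged. Repeating this gives an HN filtration. Local finiteness is inherited from the layers, since $E\mapsto\bigoplus E_k$ is exact and kills no object.
\end{proof}

We say that such a stability condition is \emph{glued with margin} $\epsilon>0$ if $\Hom(E,F[1])=0$ whenever $E$ and $F$ are stable with phases at most $\epsilon$ apart.

Let $(m_i)$ be a positive eigenvector of the adjacency matrix of the Dynkin diagram. Its eigenvalue is $2\cos(\pi/h)$. The Gepner stability condition on $\D_0$ has heart $\langle S_1,\dots,S_n\rangle$ and central charge
\begin{equation}\label{xG}
Z(S_i)=m_ie^{i\pi(1-1/2h)}\ \text{ at a source},\qquad Z(S_j)=m_je^{i\pi/2h}\ \text{ at a sink}.
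\end{equation}
All indecomposables are stable, and the Serre functor of $\D_0$ increases phases by $1-2/h$ \cite{KST}. Transport it to the other layers using \eqref{gepner}. By \eqref{serre}, the phase differences in Lemma \ref{glue} are at least $r-1+2/h$. For $r\geq2-2/h$ this defines $\sigma_G\in\Stab_s(\D)$. When $r>2-2/h$ it is glued with positive margin, and nearby points of $\Stab_s(\D)$ have the same stable objects.

The phases and log-masses for any $\sigma\in\Stab^\circ_s(\D)$ differ by bounded amounts from those for $\sigma_G$. This has two consequences. First, a bound on $m_\sigma(E)$ bounds the number of summands of $E_k$ for each fixed $k$. Second, for each $L\in\T$ the set
\[\ran(L)=\{\phi\in\R:\Hom(\cP(\phi),L)\neq0\}\]
is bounded.

\subsection{}
The next result completes the proof of Theorem \ref{main}(b).

\begin{prop}
If $r<2-2/h$, no slicing of $\D$ satisfies $\cP(\phi)[\X]=\cP(\phi+r)$.
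\end{prop}

\begin{proof}
Suppose $\cP$ is such a slicing, and let $L$ be a simple module. Since $\deg\delta<0$, there is a constant $C$ such that $\phi^-(L^{(m)})\geq-C$ and $\phi^+(L^{(m)}[m\delta+1])\leq C$ for all $m$. For fixed $E\in\D$ and large $m$, the triangle \eqref{period} and the grading give
\[\Hom(L,E)=\Hom(L^{(m)},E),\qquad\Hom(E,L)=\Hom(E,L^{(m)}[m\delta+1]).\]
The first group therefore vanishes if $\phi^+(E)<-C$, and the second if $\phi^-(E)>C$.

Let $L^{(m)}\to F$ be the truncation to phases at most $C$. The map $L^{(m)}\to L$ factors through $F$. For large $m$ we have $\Hom(L[-m\delta-1],F)=0$, so also $L^{(m)}\to F$ factors through $L$. The composite $L\to F\to L$ then differs from the identity by a map factoring through $L[-m\delta]$. But $\Hom(L[-m\delta],L)$ is a negative Ext group between modules, and vanishes. Thus $L$ is a summand of $F\in\D$. This is impossible for a non-projective module over a self-injective algebra.
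\end{proof}

\subsection{}
The following finiteness property makes the stability spaces complete. It is not formal. When $s$ is not real, the masses of the objects $S_i[k\X]$ tend to zero in one direction, so the support property does not exclude infinite chains of subobjects.

\begin{prop}\label{finite}
For each $r>2-2/h$ there is an $\eta\in(0,\tfrac12]$ with the following property. Take $\sigma\in\Stab^\circ_s(\D)$, an interval $I$ of length at most $\eta$, and $E\in\cP(I)$. Then the objects $A$ occurring in triangles $A\to E\to B$ with $A,B\in\cP(I)$ have only finitely many classes in $K$.
\end{prop}

It follows that $\cP(I)$ has finite length, so $\Stab^\circ_s(\D)$ is complete. It also follows that stability of a given object is an open condition.

The masses of the objects $A$ are bounded in terms of $E$. So by Section \ref{gluing} it is enough to show that their supports lie in a fixed finite set. We treat the cases $r<2$, $r=2$ and $r>2$ in turn.

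\begin{proof}[Proof for $r<2$]
Take $\eta=(2-r)/4$. Constants below may depend on $\sigma$ and $E$, but not on $A$. The expression
\[\chi(F,F')=\sum_de^{i\pi\deg d}\dim\Hom(F,F'[d])\]
defines a sesquilinear form on the specialisation of $K$ at $q=e^{i\pi r}$. In the basis $S_i$ the form $-e^{-i\pi r/2}\chi$ is Hermitian. Its diagonal entries are $2\cos(\pi(2-r)/2)$, and its other non-zero entries have modulus one and lie along the edges of the Dynkin tree. Its least eigenvalue is therefore $2\cos(\pi(2-r)/2)-2\cos(\pi/h)>0$. Hence
\begin{equation}\label{CS}
|\chi(F,F')|^2\leq|\chi(F,F)|\cdot|\chi(F',F')|.
\end{equation}

If $k\in\supp A$, then $\Hom(A,L[d])\neq0$ for some simple quotient $L$ of $\Lambda$ and some $d=a+k\X$. Since $\ran(L)$ is bounded and $\deg\delta>0$, there is a fixed $m$ such that $\Hom(A,L[d+m\delta])=0$ for all such $d$. By \eqref{period} we get $\Hom(A,L^{(m)}[d+m\delta+1])\neq0$. So if $F_1,\dots,F_p$ are the HN factors of $E\oplus\bigoplus_LL^{(m)}$, then
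\[\ell:=\sum_j\hom^*(A,F_j)\quad\text{satisfies}\quad\ell\geq|\supp A|,\qquad\ell\geq\hom^*(A,E).\]
We bound $\ell$ by estimating the two sides of \eqref{CS}.

If $\deg d\leq r/2$ then $\Hom(A,B[d-1])=0$ by comparing phases. Thus $\Hom(A,A[d])$ injects into $\Hom(A,E[d])$, as in Mukai's lemma on K3 surfaces. Serre duality exchanges $d$ with $\X-d$, so
\[|\chi(A,A)|\leq\hom^*(A,A)\leq2\ell.\]

Now choose $b_0$ so that $\Hom(E,F_j[a+b\X])=0$ for all $a$ and $j$ when $|b|>b_0$. The terms of $\hom^*(A,F_j)$ with $|b|\leq b_0$ involve only a fixed finite set of layers of $A$, so their sum is bounded. For the remaining $d$ we have
\[\Hom(A,F_j[d])=\Hom(B[-1],F_j[d])=\Hom(F_j[d],B[\X-1])^\vee.\]
This vanishes unless $\inf I\leq\phi(F_j)+\deg d\leq\sup I+r-1$, an interval of length at most $r-1+\eta<1$. The corresponding terms of $\chi(A,F_j)$ thus lie in a fixed sector of angle less than $\pi$. Consequently
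\[\ell\leq C+C\sum_j|\chi(A,F_j)|\leq C+C'\sqrt{\ell},\]
and $|\supp A|$ is bounded.

Finally, suppose $k\notin\supp A$ lies outside the convex hull of $\supp E$. The part of $A$ beyond $k$ is a direct summand with no maps to $E$, and is therefore zero. So $\supp A$ lies in a fixed finite set.
\end{proof}

\subsection{}\label{two}
When $r=2$, the heart $\A$ of $\sigma_G$ has finite length, and its simple objects are the $S_i[k(\X-2)]$. The argument here is the standard one; compare \cite{B2}.

\begin{proof}[Proof of Prop. \ref{finite} for $r=2$]
It suffices to show that every heart $\cP((\phi,\phi+1])$ is of the form $\beta\A$ with $\beta\in\Br$. Applying $\Tw_i^{-1}$ to the simple objects shows that $\Tw_i^{-1}\A$ is the tilt of $\A$ in which all the $S_i[k(\X-2)]$ are shifted by $[1]$. Similarly $\Tw_i\A$ is the tilt in which they are shifted by $[-1]$.

Let $\A'\subset\langle\A[1],\A\rangle$ be a heart invariant under $[\X-2]$. If $\A'\neq\A$, the torsion-free class $\A\cap\A'[-1]$ contains some $S_{i_1}$. Then $\A'$ lies between $\Tw_{i_1}^{-1}\A$ and $\A[1]$, and we can repeat the step. Each simple object at which we tilt lies in $\A$, so its class $s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$ at $q=1$ is a positive root. The word $s_{i_1}s_{i_2}\cdots$ is thus reduced, and the process stops. Hence $\A'$ is one of finitely many hearts of the form $\beta\A$.

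This proves the claim for $\sigma_G$. It then spreads over the component, since if two slicings are at distance less than $\tfrac12$, each heart of one is a tilt of a heart of the other.
\end{proof}

A stable object of phase $\phi$ is simple in $\cP((\phi-1,\phi])$. So for $r=2$ there are finitely many stable objects up to shift, and their classes at $q=1$ are roots.

\subsection{}
For $r>2$ we use the finiteness of $\T/\D$.

\begin{proof}[Proof of Prop. \ref{finite} for $r>2$]
Put $\eta_0=\min(r-2,\tfrac12)$. Call $\sigma$ \emph{finite} if it has finitely many indecomposable semistable objects up to shift. We show that if $\sigma$ is finite, then the categories $\cP((a-\eta_0,a])$, for all $a$ together, contain finitely many indecomposables up to shift. Since $\sigma_G$ is finite, it follows that the whole component is. The proposition then holds with $\eta=\eta_0/2$, because each indecomposable summand of $A$ has a non-zero map to $E$.

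By \eqref{period}, each $L\in\T$ receives a map from an object of $\D$ whose cone has arbitrarily low range. Dually, it maps to an object of $\D$ with a cone of arbitrarily high range. Truncating these objects shows that $\cP(>\phi)$ is the torsion part of a torsion pair in $\T$, and that $\cP(\leq\phi)$ is the torsion-free part of another. Under these hypotheses \cite[Theorem 1.1]{IY} states that
\[\T_\phi=\cP(>\phi)^\perp\cap{}^\perp\cP(\leq\phi+1)=\{L:\ran(L)\subset(\phi+1-r,\phi]\}\]
maps equivalently to $\T/\D$. Write $M_\phi\in\T_\phi$ for the lift of an indecomposable $M\in\T/\D$. For $\phi'<\phi$, truncation gives a triangle $M_{(\phi',\phi]}\to M_\phi\to M_{\phi'}$ with first term in $\cP((\phi',\phi])$. HN filtrations are finite and $M_{\phi+\deg\delta}\cong M_\phi[\delta]$. So there are only finitely many objects $M_{(a-\eta_0,a]}$ up to shift. It remains to show that any $J_0\in\cP((a-\eta_0,a])$ is a direct sum of these.

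Put $b=a+1-r$. We kill the maps to $J_0$ from $\cP(\leq b)$, in the manner of \cite{Ri}. Given $J_m\in\D$, the set $\ran(J_m)$ is finite. Let $\theta_m$ be its largest element in $(-\infty,b]$, and stop if there is none. Let $J_{m+1}$ be the cone of a minimal right $\cP(\theta_m)$-approximation $F_m\to J_m$. This map is also a right $\cP([\theta_m,b])$-approximation. By Wakamatsu's lemma \cite[Lemma 2.1]{J}, the cone of a minimal right approximation by an extension-closed subcategory receives no maps from that subcategory. Hence $\theta_{m+1}<\theta_m$.

The phase differences of non-zero maps between semistable objects form a finite set. Now $F_m$ has a non-zero map to $J_0$, or to $F_l[1]$ for some $l<m$. So either $\theta_m\in\ran(J_0)$, or $\theta_l-\theta_m$ belongs to a fixed finite set of positive numbers. Hence $\theta_m\to-\infty$.

Let $J$ be the homotopy colimit of the $J_m$ in the derived category of all graded modules. A semistable object $F$ has $\Hom(F,J)=0$ unless $\phi(F)\in(b,a]$. In that case $\Hom(F,J)=\Hom(F,J_m)$ as soon as $\theta_m\leq b-1$. Thus $J$ has finite-dimensional total cohomology, and $J\in\T_a$. The cones of $J_0\to J_m$ lie in $\cP(\leq b+1)\subset\cP(\leq a-\eta_0)$. So $J_0$ is the part of $J$ in phases above $a-\eta_0$, as required.
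\end{proof}

\section{Twisted periods}

Here we construct the central charges and prove the estimates needed later. We write $s=2+2\nu$ and $q=e^{2\pi i\nu}$, and put $\mathbb H=\{\nu\in\C:\Re\nu>-1/h\}$.

\subsection{}
Identify $\h$ with $V_2$ by $x(S_i)=\alpha_i(x)$, and give it a $W$-invariant Hermitian norm. The group $\C$ acts on $Y$ by lifting the scalings $x\mapsto e^\lambda x$. Fix a lift to $Y$ of the chamber
\[\mathcal C=\{x\in\h:\Im\alpha_i(x)>0\text{ for all }i\}.\]
The standard generator $b_i\in\Br$ takes $\mathcal C$ to the adjacent chamber across $\alpha_i\in\R_{<0}$, and it acts on $\D$ by $\Tw_i$. Let $x_G\in\mathcal C$ be the point \eqref{xG}.

For $x\in\h^{\reg}$ and $\xi\in\h$ put
\[|\xi|_x=\max_{\alpha\in R}\Big|\frac{\alpha(\xi)}{\alpha(x)}\Big|,\qquad\xi*\xi=\sum_{\alpha>0}\frac{\alpha(\xi)^2}{\alpha(x)}\,\alpha^\vee.\]
For a root $\gamma$, the number $\gamma(\xi*\xi)$ is the sum of $2\gamma(\xi)^2/\gamma(x)$ and of terms
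\begin{equation}\label{pair}
\frac{\alpha(\xi)^2}{\alpha(x)}+\frac{\alpha'(\xi)^2}{\alpha'(x)}=\gamma(\xi)\Big(\frac{\alpha(\xi)}{\alpha(x)}+\frac{\alpha'(\xi)}{\alpha'(x)}\Big)-\gamma(x)\frac{\alpha(\xi)\alpha'(\xi)}{\alpha(x)\alpha'(x)},
\end{equation}
one for each pair of roots with $\alpha+\alpha'=\gamma$. Hence
\begin{equation}\label{bounded}
|\xi*\xi|_x\leq C|\xi|_x^2
\end{equation}
with $C$ independent of $x$.

\subsection{}
Equation \eqref{dunkl} says that $df$ is a flat section of the Dunkl connection, which is flat \cite{CHL}. Since $\sum_{\alpha>0}\alpha(\xi)\alpha^\vee=h\xi$, any flat form $p$ satisfies $d(p(x))=(1+h\nu)p$. So for $\nu\in\mathbb H$ the twisted periods correspond to the flat forms, and span a space of dimension $n$.

\begin{prop}\label{periods}
For $\nu\in\mathbb H$ there are maps $Z_\nu\colon Y\to V_s$, holomorphic in $(\nu,x)$, whose components $f_i=Z_\nu(S_i)$ are twisted periods, such that:
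\begin{itemize}
\item[(a)] $Z_\nu$ is $\Br$-equivariant, and $Z_0(x)=x$;
\item[(b)] $|f_i(x)|\leq Ce^{C|\nu|}$ on each closed half-plane in $\mathbb H$, locally uniformly in $x$;
\item[(c)] $Z_\nu$ is a local isomorphism;
\item[(d)] $f_i(x_G)=a(\nu)\,\alpha_i(x_G)$ for a nowhere-vanishing function $a$.
\end{itemize}
\end{prop}

\begin{proof}
The residue of the connection along $\alpha_i=0$ is $2\nu\Pi$, where $\Pi$ is the orthogonal projection to $\C\alpha_i$. Since $\Re2\nu>-1$, there is a flat form $\alpha_i^{2\nu}\omega_i$, unique up to scale, such that $\omega_i$ is holomorphic along the face $\alpha_i=0$ of $\mathcal C$ and is a nowhere-zero multiple of $\alpha_i$ there. Call it the $i$th vanishing form.

On a normal line with co-ordinate $t=\alpha_i$, the equation reads $\dot p=(2\nu\Pi/t+\nu\sum B_lt^l)p$ with $B_l$ independent of $\nu$. The vanishing form $t^{2\nu}\sum p_mt^m$ is determined by
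\[p_0=\alpha_i,\qquad\big(m+2\nu(1-\Pi)\big)p_m=\nu\sum_lB_lp_{m-1-l}.\]
As $h\geq3$ we have $|m+2\nu|\geq m/3$ on $\mathbb H$. So the series is holomorphic in $\nu$, and is majorised by $C(1-Ct)^{-C|\nu|}$. By Gronwall's inequality, the form is $O(e^{C|\nu|})$ on compact subsets of $Y$.

Let $f_1$ be the twisted period obtained in this way for $i=1$. Let $\Br$ act on functions by $(\beta f)(x)=f(\beta^{-1}x)$. Each class $[S_i]$ has the form $\pm q^k\beta[S_1]$, and we define $f_i=\pm q^k\beta f_1$ accordingly. Then $f_i\neq0$, and (b) holds.

For small $\nu$, the generator $b_i$ acts as a reflection with eigenvalue $-q^{-1}$, both on the twisted periods and on the specialisation of $K$. The eigenlines are given by the vanishing form and by $[S_i]$ respectively. Both representations are thus Hecke algebra deformations of the reflection representation of $W$. They are isomorphic because $\C W$ is semisimple. So for small $\nu$, property (a) holds, $df_i$ is a multiple of the $i$th vanishing form, and $b_i-1$ has image in $\C f_i$. By analytic continuation the same is true for all $\nu\in\mathbb H$.

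If (c) fails, there is a non-zero flat vector field $\xi$ killed by all the $df_i$. It is invariant under each $b_i$, so it descends to a $W$-invariant field on $\h^{\reg}$ with
\[\partial_{\xi'}\xi=-\nu\sum_{\alpha>0}\frac{\alpha(\xi')\alpha(\xi)}{\alpha(x)}\,\alpha^\vee.\]
Near the face $\alpha_i=0$, the relation $\omega_i(\xi)=0$ gives $|\alpha_i(\xi)|\leq C|\alpha_i(x)||\xi|$. The equation then shows that $\xi$ is bounded there. Hence $\xi$ extends holomorphically to $\h$. It is homogeneous of degree $-h\nu$, which has real part less than one. So it is constant and $W$-invariant, and hence zero. This proves (c).

For (d), let $b_+$ and $b_-$ be the products of the $b_i$ over the sources and the sinks. Let $x'$ be the point \eqref{xG} with sources and sinks interchanged. Following the rotation through the walls gives $e^{i\pi/h}x_G=b_+x'$ and $e^{i\pi/h}x'=b_-x_G$. Thus $b_+b_-x_G=e^{2\pi i/h}x_G$. On $K$ we have
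\[\Tw_i[S_i]=-q^{-1}[S_i],\qquad\Tw_i[S_j]=[S_j]+[S_i],\qquad\Tw_j[S_i]=[S_i]+q^{-1}[S_j],\]
the last two for an arrow $i\to j$. Multiplying out, $b_+b_-$ acts by $q^{-1}c$, where $c$ is the matrix of a Coxeter element. Equivariance and homogeneity now give $Z_\nu(x_G)\circ c^{-1}=e^{2\pi i/h}Z_\nu(x_G)$ for all $\nu$. This eigenvalue is simple, which gives the proportionality. Finally $a(\nu)\neq0$ by (c), since $(1+h\nu)Z_\nu=\partial_xZ_\nu$.
\end{proof}

\subsection{}
For real $\nu\geq0$ we need a bound which holds up to the root hyperplanes.

\begin{lemma}\label{wall}
There is a constant $C$ such that $|df_i|\leq C^{1+\nu}$ and $|f_i(x)|\leq C^{1+\nu}|\alpha_i(x)|$, for all $\nu\geq0$ and all $x\in\mathcal C$ with $|x|\leq1$.
\end{lemma}

\begin{proof}
Take $\varrho\in\h$ with $\alpha_j(\varrho)=1$ for all $j$. Along the ray $x+it\varrho$ a flat form $p$ satisfies
\[\frac{d}{dt}|p|^2=2\nu\sum_{\alpha>0}\Re\Big(\frac{i\alpha(\varrho)}{\alpha(x+it\varrho)}\Big)|p(\alpha^\vee)|^2\geq0,\]
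where roots have squared length $2$. For $x$ in a bounded part of $\mathcal C$, the points $x+i\varrho$ lie in a compact subset of $\mathcal C$. The first bound therefore follows from Prop. \ref{periods}(b). For the second, integrate from the face $\alpha_i=0$, where $f_i$ vanishes, keeping the other $\alpha_j$ fixed.
\end{proof}

\subsection{}\label{superpose}
We now approximate an arbitrary twisted period by sums of those with rational $\nu\geq0$. Let $\psi$ be a holomorphic map from a neighbourhood of a disc $|y|\leq R_0$ to $\mathbb H$, where $R_0>1$ and $\psi(0)=0$. For an integer $N\geq1$ put
\[g_N(y)=\exp\Big(N\int_0^y\psi(t)\frac{dt}{t}\Big)=\sum_{j\geq0}c_{N,j}\,y^j.\]

\begin{lemma}\label{wkb}
As $N\to\infty$ we have
\[\frac1{g_N(y)}\sum_{j\geq0}c_{N,j}\,y^j\,Z_{j/N}(x)(S_i)\lra Z_{\psi(y)}(x)(S_i),\]
uniformly for $|y|\leq1$ and locally uniformly for $x\in Y$.
\end{lemma}

\begin{proof}
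Let $\nu_1\leq0$ be the minimum of $\Re\psi$ on the disc, and take $\nu_0\in(-1/h,\nu_1)$. The function $\Phi(\nu)=Z_\nu(x)(S_i)$ has exponential type on $\Re\nu\geq\nu_0$. It therefore has a P\'olya representation
\[\Phi(\nu)=\int_\Gamma e^{\nu z}\,\widehat\Phi(z)\,dz\quad(\Re\nu>\nu_0),\qquad|\widehat\Phi(z)|\leq Ce^{-\nu_0\Re z},\]
where $\Gamma$ is the boundary of a large half-strip $\{\Re z\leq b,\ |\Im z|\leq b\}$. Explicitly, $2\pi i\,\widehat\Phi(z)=\int e^{-\mu z}\Phi(\mu)d\mu$ along a ray from $\nu_0$. The ray points up, right or down when $z$ lies on the bottom, right or top side of $\Gamma$ respectively. The representation follows by integrating over $z$ first and using Cauchy's formula.

For large $N$, the left-hand side in the lemma is thus
\[\int_\Gamma\frac{g_N(ye^{z/N})}{g_N(y)}\,\widehat\Phi(z)\,dz,\qquad\text{where}\quad\frac{g_N(ye^{z/N})}{g_N(y)}=\exp\int_0^z\psi(ye^{w/N})\,dw.\]
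This ratio tends to $e^{\psi(y)z}$, and on $\Gamma$ it is bounded by $Ce^{\nu_1\Re z}$. Dominated convergence gives the result.
\end{proof}

\section{Stability conditions}

We now prove Theorem \ref{main}(a). We first lift $Z_\nu$ to a map $Y\to\Stab^\circ_s(\D)$, and then show that this map is proper.

\subsection{}
We begin with $s=2$. Let $\Delta=\prod_{\alpha\in R}\alpha$, an invariant polynomial of degree $nh$.

\begin{lemma}\label{seed}
The map $Z_0$ has an equivariant lift $\Psi_2\colon Y\to\Stab^\circ_2(\D)$ taking $x_G$ to $\sigma_G$. There is a constant $C_0$ such that for real $\mu\geq0$ and $|x|,|\xi|\leq1$,
\[\|Z_\mu(x)\|_{\Psi_2(x)}+\|\Delta(x)\,\partial_\xi Z_\mu(x)\|_{\Psi_2(x)}\leq C_0^{1+\mu}.\]
\end{lemma}

\begin{proof}
By Section \ref{two}, a point $\sigma$ with central charge $x\in\h^{\reg}$ has $\|\xi\|_\sigma\leq|\xi|_x$. So paths in $\h^{\reg}$ lift, by completeness. The heart is $\A$ on $\mathcal C$, and it tilts to $\Tw_i\A$ on crossing into $b_i\mathcal C$. This gives equivariance.

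Let $E$ be stable for $\Psi_2(x)$. Rotate $x$ by a scalar of modulus one, so that the phase of $E$ is slightly less than $1$. Then $x$ lies in a chamber $\beta\mathcal C$, and $E$ is simple in $\beta\A$. Since $\mu$ is real, rotations and shifts do not change $|Z_\mu(E)|$. So we may assume $x\in\mathcal C$ and $E=S_i$, and apply Lemma \ref{wall}.
\end{proof}

\subsection{}
Let $\Stab_{(N)}(\D)$ be the ordinary space of stability conditions with the support property for the finite rank lattice $K/(q^N-1)K$. We do not impose \eqref{gepner}. At each of its points only finitely many semistable classes have mass below a given bound. Hence $\cP(I)$ has finite length whenever $I$ has length less than one, the components are complete, and stability is an open condition. This space contains the image of $\Psi_2$.

Consider a path $\sigma_t$ of bounded speed in $\Stab_{(N)}(\D)$ or in $\Stab^\circ_s(\D)$. If $E$ is $\sigma_0$-semistable, its $\sigma_t$-phases lie in an interval of length $O(t)$. So $m_{\sigma_t}(E)\leq(1+O(t^2))|Z_t(E)|$, and for any $U$,
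\begin{equation}\label{second}
|U(E)/Z_t(E)|\leq(1+O(t^2))\,\|U\|_{\sigma_t}.
\end{equation}
The implied constant depends only on the speed.

\begin{lemma}\label{gradient}
Consider a holomorphic map from the unit ball of a finite-dimensional normed space to one of these stability spaces, and put $\lambda(x)=\max_{|\xi|=1}\|\partial_\xi Z(x)\|$. If $\|\partial_\xi^2Z\|\leq C\lambda|\xi|^2$ everywhere, then $\lambda(0)\leq1+C$.
\end{lemma}

\begin{proof}
Take $\varrho<1$ and let $x$ maximise $(\varrho-|x|)\lambda(x)$. We may assume $\lambda=\lambda(x)>0$. Choose a unit vector $\xi$, and objects $E_m$ semistable at $x$, with $\partial_\xi Z(E_m)/Z(E_m)\to-\lambda$. The derivative of this ratio along $\xi$ is $\partial_\xi^2Z/Z-(\partial_\xi Z/Z)^2$. So \eqref{second} gives
\[\lambda(x+t\xi)\geq\lambda+t(\lambda^2-C\lambda)-O(t^2)\qquad(t>0).\]
Maximality forces $\lambda-C\leq1/(\varrho-|x|)$. Hence $\varrho\lambda(0)\leq(\varrho-|x|)\lambda\leq1+C$.
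\end{proof}

The next lemma is the classical argument for Hartogs radii. It applies because the norms $\|\cdot\|_\sigma$ obey the maximum principle.

\begin{lemma}\label{hartogs}
Let $\rho_0$ be a positive continuous function on a complex manifold, with $-\log\rho_0$ plurisubharmonic. Let $Z(\zeta;v)$ be a holomorphic family of central charges for $|\zeta|<\rho_0(v)$, with a given holomorphic lift to $\Stab_{(N)}(\D)$ along $\zeta=0$. Let $\rho(v)\leq\rho_0(v)$ be the radius of the largest disc in $\zeta$ to which the lift at $v$ extends. Then $-\log\rho$ is plurisubharmonic.
\end{lemma}

\begin{proof}
Suppose first that $\sigma_t$ and $U_t$ depend holomorphically on $t$. For $\epsilon>0$, the supremum over all $E$ of $|U_t(E)|/m_{\sigma_t}(E)^{1+\epsilon}$ is continuous in $t$. At any $t_0$ it is attained by a stable object $E$, which remains stable nearby. Its logarithm is thus bounded below near $t_0$ by the subharmonic function $\log|U_t(E)|-(1+\epsilon)\log|Z_t(E)|$, with equality at $t_0$. So it is subharmonic. Letting $\epsilon\to0$, we see that $\|U_t\|_{\sigma_t}$ obeys the maximum principle.

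A lift over a closed disc extends to a neighbourhood, so $\rho$ is lower semi-continuous. Take a holomorphic disc $v(t)$ with $|t|\leq1$, and a polynomial $f$ with $|e^{f(t)}|<\rho(v(t))$ for $|t|=1$. We must prove this inequality for $|t|\leq1$. It holds there with $\rho_0$ in place of $\rho$. Let $c$ be the supremum of the numbers $c'\leq1$ such that $c'|e^f|<\rho$ on the whole disc.

The family $Z(we^{f(t)};v(t))$ lifts for $|w|<c$. By the maximum principle, $\|\partial_wZ\|$ is bounded by its maximum on the compact set $|t|=1$, $|w|\leq1$. By completeness the lift extends to $|w|\leq c$. Thus $c|e^f|<\rho$ on the whole disc, and $c=1$.
\end{proof}

\subsection{}
From now on fix $\nu\in\mathbb H$. Choose a M\"obius map $\psi$ as in Section \ref{superpose} with $\psi(1)=\nu$, taking $\psi=0$ if $\nu=0$. Define
\[Z^N(x)=\frac1{g_N(1)}\sum_{j\geq0}c_{N,j}\,Z_{j/N}(x).\]
This factors through $K/(q^N-1)K$ and is $\Br$-equivariant. Apply Lemma \ref{wkb} with $y=e^{2\pi ik/N}$, and note that $g_N(y)/g_N(1)\to e^{2\pi ik\nu}$. This shows that
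\begin{equation}\label{conv}
Z^N(x)(E)\lra Z_\nu(x)(E)
\end{equation}
for each fixed $E$, locally uniformly in $x$.

\begin{prop}\label{approx}
There is an $\epsilon>0$ such that, for all large $N$, the map $Z^N$ has an equivariant holomorphic lift $\sigma^N$ to $\Stab_{(N)}(\D)$ over $Y_\epsilon=\{x\in Y:|x|<\epsilon\}$, with the following properties.
\begin{itemize}
\item[(a)] $\|\Delta(x)\,\partial_\xi Z^N(x)\|_{\sigma^N(x)}\leq|\xi|/\epsilon$.
\item[(b)] Fix $x_0=e^{-\lambda}x_G\in Y_\epsilon$ with $\lambda>0$. The $\sigma^N(x_0)$ are glued with a margin independent of $N$. The mass and phase of each stable object converge to those for a point $\sigma_0\in\C\cdot\sigma_G\subset\Stab^\circ_s(\D)$.
\end{itemize}
\end{prop}

\begin{proof}
For $v=(x,\xi)\in Y\times\h$, write $|v|=\max(|x|,|\xi|)$ and set
\[Z(\zeta;v)=\big(1+\zeta^{nN}\Delta(x)\partial_\xi\big)\sum_{j\geq0}c_{N,j}\,\zeta^j\,Z_{j/N}(x).\]
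This family is equivariant, and by homogeneity
\begin{equation}\label{scale}
Z(\zeta;e^\lambda v)=e^\lambda Z(e^{h\lambda/N}\zeta;v).
\end{equation}
By Lemma \ref{seed} it converges for $|\zeta|<\rho_0(v)=R_0(C_0|v|^h)^{-1/N}$. At $\zeta=0$ it lifts to $\Psi_2(x)$. Define $\rho$ as in Lemma \ref{hartogs}, and put $\Theta=-(N/h)\log\rho$.

\emph{Near the Gepner point.} Take $|\zeta|\leq1$ and put $y_k=\zeta e^{2\pi ik/N}$. By Lemma \ref{wkb} and Prop. \ref{periods}(d), the ratios
\[\frac{Z(\zeta;v)(S_i[k\X])}{g_N(y_k)\,a(\psi(y_k))\,\alpha_i(x_G)}\]
are as close to $1$ as we wish, once $N$ is large and $v$ lies in a small ball around $v_0=(x_G,0)$. The radius $\epsilon$ of this ball is independent of $N$, $\zeta$ and $k$. So each layer carries a stability condition with this central charge, close to a rotation of the Gepner one. For $F\in\D_0$ indecomposable with Gepner phase $\phi_G(F)$, the phase of $F[k\X]$ is as close as we wish to
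\begin{equation}\label{phases}
\phi_G(F)+2k+\tfrac1\pi\Im\log\big(g_N(y_k)\,a(\psi(y_k))\big).
\end{equation}
Here we use the logarithm which vanishes at $y_k=0$.

Increasing $k$ by one increases \eqref{phases} by $2+2\Re\psi(y_k)+o(1)$, which exceeds $2-2/h$ by a fixed amount. So Lemma \ref{glue} applies with a uniform margin. The result is continuous in $\zeta$, and equals $\Psi_2(x)$ at $\zeta=0$. Hence $\Theta\leq0$ on the ball $|v-v_0|\leq\epsilon$.

\emph{Everywhere else.} By equivariance $\Theta$ descends to $\h^{\reg}\times\h$. It is plurisubharmonic by Lemma \ref{hartogs}, and $\Theta(e^\lambda v)=\Theta(v)+\Re\lambda$ by \eqref{scale}. Lemma \ref{seed} shows that $\|Z(\zeta;v)-Z(0;v)\|_{\Psi_2(x)}\to0$ as $\zeta\to0$, uniformly for $|v|\leq1$. So $\Theta(v)\leq\log|v|+C_N$ for some constant $C_N$. In particular $\Theta$ extends to a plurisubharmonic function on $\h\times\h$.

On each complex line through $v_0$, the function $\Theta(v)-\log(|v-v_0|/\epsilon)$ is subharmonic and bounded above outside the ball. It is non-positive on the boundary circle, and hence non-positive everywhere outside. Replacing $v$ by $e^\lambda v$ and letting $\lambda\to+\infty$ gives
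\[\Theta(v)\leq\log(|v|/\epsilon).\]
The constant $C_N$ has disappeared, and $\rho(v)>1$ whenever $|v|<\epsilon$.

Let $\sigma^N(x)$ be the lift at $\zeta=1$ and $\xi=0$, rescaled by $g_N(1)^{-1}$ using the same logarithm. Part (a) is Lemma \ref{gradient}, with $C=0$, applied to the family which is linear in $\xi$. For (b), equation \eqref{scale} expresses $\sigma^N(x_0)$ through the glued stability condition at $v_0$ with $\zeta=e^{-h\lambda/N}$. Convergence follows from \eqref{conv} and \eqref{phases}, since the error in \eqref{phases} tends to zero at $v_0$.
\end{proof}

\subsection{}
To pass to the limit we use two functions describing the HN polygon; compare \cite{Ik2}. For a stability condition $\sigma$, let $H^\theta$ be the cohomology functor with values in the heart $\cP((\theta,\theta+1])$. Let $E_{>\theta}$ be the part of $E$ in phases above $\theta$. Put
\[u_\sigma(E,\theta)=\Im\big(e^{-i\pi\theta}Z(H^\theta E)\big),\qquad w_\sigma(E,\theta)=\Im\big(e^{-i\pi\theta}Z(E_{>\theta})\big).\]
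The function $u$ is non-negative, and is subadditive on triangles by the long exact sequence. We have
\[w(E,\theta)=\sum_{j\geq0}(-1)^ju(E,\theta+j),\qquad m(E)=\frac\pi2\int u(E,\theta)\,d\theta,\]
and $u(E,\theta)=w(E,\theta)+w(E,\theta+1)$. The functions $u(E,\cdot)$ determine $\sigma$.

For any triangle $A\to E\to B$, take the alternating sum along the long exact sequence as far as $H^\theta E$. This gives $w(A,\theta)\leq w(E,\theta)+\sum_{j\geq1}u(B,\theta+j)$, and hence
\begin{equation}\label{variational}
\Im\big(e^{-i\pi\theta}Z(A)\big)\leq w(E,\theta)+\sum_{j\geq1}u(B,\theta+j)+\sum_{j\leq-2}u(A,\theta+j).
\end{equation}
Suppose next that phases for $\sigma$ and $\sigma'$ differ by at most $\tfrac18$, and masses by a factor of at most $2$. Subadditivity over the HN factors for $\sigma$ gives
\begin{equation}\label{compare}
u_{\sigma'}(E,\theta)\leq6\,u_\sigma(E,\theta-\tfrac14)+6\,u_\sigma(E,\theta+\tfrac14).
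\end{equation}

The convergence \eqref{conv} is not uniform in the layer. The next lemma lets us discard distant layers.

\begin{lemma}\label{cut}
Let $\sigma$ be glued with margin $\epsilon$. Suppose the phases of $A\in\D$ lie in an interval of length $p\epsilon$, where $p$ is an integer. For each integer $l>2p$ there is a triangle
\[A_{\inn}\oplus A_{\out}\lra A\lra A_{\midd}\]
with $A_{\inn}$, $A_{\midd}$ and $A_{\out}$ supported in $|k|<l$, in $\big||k|-l\big|\leq2p$ and in $|k|>l$ respectively. The stable factors of $A$ are divided into three groups, of which these three objects are extensions.
\end{lemma}

\begin{proof}
Grouping HN factors gives a filtration $0=A^0\to\cdots\to A^p=A$ whose factors $F^j$ are direct sums of stable objects. Split $F^j$ into parts $F^j_{\inn}$, $F^j_{\midd}$ and $F^j_{\out}$, the middle part being supported in $\big||k|-l\big|\leq2j$. Suppose the triangle has been built for $A^{j-1}$. There are no maps between layers at distance two or more. So $F^j_{\inn}[-1]\to A^{j-1}$ lifts to $A^{j-1}_{\inn}$, and $F^j_{\out}[-1]\to A^{j-1}$ lifts to $A^{j-1}_{\out}$. Let $A^j_{\inn}$ and $A^j_{\out}$ be the cones of these lifts. The $3\times3$ lemma gives the triangle for $A^j$.
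\end{proof}

\begin{prop}\label{lift}
The map $Z_\nu$ has a $\Br$-equivariant holomorphic lift $\Psi\colon Y\to\Stab^\circ_s(\D)$.
\end{prop}

\begin{proof}
Let $x_t$ be a smooth path in $Y_\epsilon$ starting at $x_0$, and put $\sigma^N_t=\sigma^N(x_t)$. By Prop. \ref{approx}(a), these paths have speed bounded independently of $N$. Let $\sigma_t$ be the lift of $Z_\nu(x_t)$ starting at $\sigma_0$, for as long as it exists. Call a set of objects \emph{bounded} if its supports, and its masses and phases for $\sigma_0$, are bounded. We claim that for each such $t$ and each $\theta$,
\begin{equation}\label{claim}
w_{\sigma^N_t}(E,\theta)\lra w_{\sigma_t}(E,\theta)\quad\text{uniformly on bounded sets.}
\end{equation}

For $t=0$ this follows from Prop. \ref{approx}(b) and Lemma \ref{glue}. Suppose it holds at $t_0$. By subdividing the path, it is enough to prove it at any $t$ for which \eqref{compare} applies to $\sigma_t,\sigma_{t_0}$ and to all the pairs $\sigma^N_t,\sigma^N_{t_0}$. Write $u,w$ for the functions attached to $\sigma_t$, and $u^N,w^N$ for those attached to $\sigma^N_t$. Passing through $t_0$ gives, uniformly for $F$ in a bounded set,
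\begin{equation}\label{rough}
u(F,\theta)\leq144\max_{|\theta'-\theta|\leq1/2}u^N(F,\theta')+o(1),
\end{equation}
and the same with $u$ and $u^N$ exchanged.

Fix $\theta$, a bounded set, and $\kappa>0$. For $E$ in the set, let $A\to E\to B$ be its truncation at $\theta$ for $\sigma^N_t$. The mass and phases of $A$ for $\sigma^N_0$ are bounded independently of $N$ and $E$. Apply Lemma \ref{cut} for $\sigma^N_0$. By the pigeonhole principle we can choose $l$ so that $\supp E\subset(-l,l)$ and $A_{\midd}$ has mass at most $\kappa$, with $l$ bounded in terms of $\kappa$ and the given set. Let $B_{\inn}$ be the cone of $A_{\inn}\to E$. For large $N$, the objects $A_{\inn}$ and $B_{\inn}$ range over a bounded set, and the bound on their phases does not depend on $\kappa$.

Since $\Hom(A_{\out},E)=0$, the octahedral axiom gives a triangle
\[A_{\midd}\lra B_{\inn}\oplus A_{\out}[1]\lra B.\]
Now $u^N(A,\theta')=0$ for $\theta'\leq\theta-1$, and $u^N(B,\theta')=0$ for $\theta'\geq\theta$. By subadditivity,
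\begin{align*}
u^N(A_{\inn},\theta')+u^N(A_{\out},\theta')&=O(\kappa)\qquad(\theta'\leq\theta-1),\\
u^N(B_{\inn},\theta')+u^N(A_{\out},\theta'-1)&=O(\kappa)\qquad(\theta'\geq\theta).
\end{align*}
In particular $A_{\out}$ has mass $O(\kappa)$. By \eqref{rough}, the two sums in \eqref{variational} are $O(\kappa)+o(1)$ for the triangle $A_{\inn}\to E\to B_{\inn}$ and the stability condition $\sigma_t$. Using \eqref{conv} we obtain
\[w^N(E,\theta)=\Im\big(e^{-i\pi\theta}Z^N(A_{\inn})\big)+O(\kappa)\leq w(E,\theta)+O(\kappa)+o(1).\]
The reverse inequality follows in the same way, by truncating for $\sigma_t$ and applying Lemma \ref{cut} for $\sigma_0$. Since $\kappa$ is arbitrary, this proves \eqref{claim}.

It follows that $m_{\sigma^N_t}(E)\to m_{\sigma_t}(E)$ for every $E$. The bound on the speed of $\sigma^N_t$ therefore passes to $\sigma_t$. By completeness, the lift exists along the whole path. By \eqref{claim} it depends only on the endpoint, and is equivariant. This defines $\Psi$ on $Y_\epsilon$. Since $Z_\nu$ is homogeneous, the actions of $\C$ extend it to $Y$.
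\end{proof}

Apply Lemma \ref{gradient} to the balls $\{x+\xi:|\xi|_x<\tfrac12\}$. Its hypothesis holds by \eqref{dunkl} and \eqref{bounded}. We conclude that there is a constant $C$ with
\begin{equation}\label{uniform}
\|\partial_\xi Z_\nu(x)\|_{\Psi(x)}\leq C|\xi|_x\qquad\text{for all }x\in Y.
\end{equation}

\subsection{}
Two more lemmas are needed to show that $\Psi$ is proper. Let $z\in\Br$ be the central element which acts on $Y$ as $e^{2\pi i}$. It acts on the open set $\Psi(Y)$, and hence on all of $\Stab^\circ_s(\D)$, by an element of $\C$.

\begin{lemma}\label{discrete}
The group $\Br/\langle z\rangle$ acts properly discontinuously on $\Stab^\circ_s(\D)/\C$.
\end{lemma}

\begin{proof}
Let $G\subset\Br$ be the subgroup which permutes the stable objects of $\sigma_G$. A finite index subgroup of $G$ takes each $S_i$ to a shift $S_i[d]$. Since $Q$ is connected, $d$ is independent of $i$, and we get a homomorphism to $(\Z\oplus\Z\X)/(\X-2)\cong\Z$. This is injective, because Brav and Thomas show that a braid is determined by the image of $\bigoplus S_i$ in the CY$_2$ category \cite[proof of Theorem 3.1]{BT}. Hence $\langle z\rangle$ has finite index in $G$.

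A braid which moves the image of $\sigma_G$ in $\Stab^\circ_s(\D)/\C$ by a small enough distance belongs to $G$. The result follows, since the action is isometric and closed balls are compact.
\end{proof}

\begin{lemma}\label{entire}
Let $\tau\mapsto\sigma_\tau$ be a holomorphic map $\C\to\Stab^\circ_s(\D)$ of bounded speed, whose central charge satisfies $Z''=\kappa Z'$ for some $\kappa\neq0$. Then its image lies in one $\C$-orbit.
\end{lemma}

\begin{proof}
The functions $\zeta_E=Z'(E)/\kappa Z(E)$ satisfy $\zeta'=\kappa\zeta(1-\zeta)$. Let $\Omega\subset\C$ be the closure of the set of values $\zeta_E(\tau)$, for all $\tau$ and all $\sigma_\tau$-semistable $E$. It is compact. Take $p\in\C$, and let $\zeta_0$ be a point of $\Omega$ furthest from $p$. Apply \eqref{second} to $U=Z'/\kappa-pZ$ along a sequence with $\zeta_E(\tau)\to\zeta_0$. This shows that the solution with $\zeta(0)=\zeta_0$ satisfies
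\[|\zeta(t)-p|\leq(1+O(|t|^2))\,|\zeta_0-p|\]
for small complex $t$. Hence $\zeta'(0)=0$, and $\zeta_0\in\{0,1\}$. Since $p$ is arbitrary, $\Omega\subset[0,1]$.

Stability is an open condition, and a real holomorphic function is constant. So $\zeta_E$ is identically $0$ or $1$ for any $E$ which is stable at some $\tau$. Such an $E$ is semistable for all $\tau$. Indeed this condition is closed. It is also open, since the stable factors of $E$ share its value of $\zeta$ by convexity, and so stay stable of equal phase nearby.

The phase of $E$ is therefore $\zeta_E\Im(\kappa\tau)/\pi$ plus a constant. By \eqref{serre}, a non-zero map between semistable objects changes the phase by at most $r$. So there are no maps between stable objects with different values of $\zeta$. But $\D$ is not a direct sum, as the $S_i$ are indecomposable and $Q$ is connected. Thus only one value occurs, and $Z_\tau$ is a multiple of $Z_0$.
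\end{proof}

\subsection{}
We can now finish the argument.

\begin{proof}[Proof of Theorem \ref{main}(a)]
By Props. \ref{periods} and \ref{lift}, the map $\Psi$ is an equivariant local isomorphism with the required central charge. We show that it is proper. Suppose that $\Psi(x_m)\to\sigma$. Passing to a subsequence, the images of $x_m/|x_m|$ converge to some $\bar x\in\h$.

Suppose $\bar x\notin\h^{\reg}$. Let $R'\subsetneq R$ be the set of roots vanishing at $\bar x$. Let $R_1$ be an irreducible component of $R'$, with Coxeter number $h_1\leq h$, and let $\varpi$ be the orthogonal projection of $\h$ to the span of its coroots. Put
\[x_m(\tau)=x_m+(e^\tau-1)\varpi x_m,\qquad e_m=x_m'(\tau)=\varpi x_m(\tau).\]
The ratio $\alpha(e_m)/\alpha(x_m(\tau))$ equals $1$ for $\alpha\in R_1$, and equals $0$ for $\alpha\in R'\setminus R_1$. For $\alpha\notin R'$ it tends to zero, locally uniformly in $\tau$. So for large $m$ the curves $x_m(\tau)$ lift to $Y$ over any given disc.

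The roots of $R_1$ contribute exactly $h_1e_m$ to $e_m*e_m$. The contribution of the other roots tends to zero in the norm $|\cdot|_{x_m(\tau)}$. This is clear when it is evaluated on a root outside $R'$, and follows from \eqref{pair} for a root in $R'$. By \eqref{dunkl} and \eqref{uniform}, the curves $\Psi(x_m(\tau))$ therefore have bounded speed, and their central charges satisfy
\[\|Z''-\kappa Z'\|\lra0,\qquad\kappa=1+h_1\nu.\]
Here $\Re\kappa>0$ because $h_1\leq h$. By the Arzel\`a--Ascoli theorem, a subsequence converges to an entire curve through $\sigma$. Lemma \ref{entire} shows that this curve lies in $\C\cdot\sigma$.

Now $x_m(2\pi i)=\beta_mx_m$, where $\beta_m$ is a pure braid. It winds once around the hyperplanes of $R_1$, and has winding number zero around all the others. By Lemma \ref{discrete}, for large $m$ the braid $\beta_m$ fixes the image of $\sigma$ in $\Stab^\circ_s(\D)/\C$, and so has finite order modulo $z$. This is impossible, because $z$ winds once around every hyperplane.

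Hence $\bar x\in\h^{\reg}$. We can then write $x_m=\beta_me^{\lambda_m}y_m$, with $\beta_m\in\Br$ and $y_m$ convergent in $Y$. By Lemma \ref{discrete}, after passing to a subsequence and absorbing powers of $z$ into $\lambda_m$, we may take $\beta_m$ to be constant. Since $\C$ acts properly on $\Stab^\circ_s(\D)$ and $1+h\nu\neq0$, the $\lambda_m$ are bounded. So $(x_m)$ has a convergent subsequence, and $\Psi$ is proper.

Thus $\Psi$ is a finite covering of $\Stab^\circ_s(\D)$. By Deligne's theorem \cite{De} the manifold $Y$ is contractible. A non-trivial finite group cannot act freely on a finite-dimensional contractible manifold. The deck group is therefore trivial, and $\Psi$ is an isomorphism.
\end{proof}

\end{document}
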